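\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dd}{\,d}
\newcommand{\common}{\mathcal M}
\newcommand{\exc}{\mathcal E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Common invariant measures for beta-transformations]{Common invariant measures for beta-transformations:\\ independent bases and powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{beta-transformation, common invariant measure, measure rigidity, zero entropy, multiplicative independence}

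\begin{document}
\begin{abstract}
We study two beta-transformations whose bases are multiplicatively independent and not both integers. All their common singular invariant probabilities are carried by one finite set, which is the set of common fixed points if a base is irrational. No entropy, ergodicity or Pisot assumption is made. We obtain the same fixed-point description for an irrational base and any of its higher integer powers, and for all other dependent pairs with an irrational base outside an explicit set of Hausdorff dimension zero. For the pairs left over, we obtain it for measures of zero entropy.
\end{abstract}
\maketitle

\section{Introduction}

A real base $b>1$ acts on $X\coloneqq[0,1)$ through the \textbf{beta-transformation}
$$
T_b(x)\coloneqq bx-\lfloor bx\rfloor .
$$
Exactly one $T_b$-invariant probability is absolutely continuous with respect to Lebesgue measure $\lambda$, namely the \textbf{R\'enyi--Parry measure} $\nu_b$ \cite{Parry,Renyi}. For distinct $\beta,\gamma>1$, let $\common(\beta,\gamma)$ be the set of Borel probabilities on $X$ preserved by both $T_\beta$ and $T_\gamma$. It contains every probability on the finite set of \textbf{common fixed points}
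$$
F\coloneqq\{x\in X:(\beta-1)x\in\Z,\ (\gamma-1)x\in\Z\}.
$$
This set is governed by the ratio
$$
a\coloneqq\frac{\gamma-1}{\beta-1}.
$$
If $a$ is irrational, then $F=\{0\}$. If $a$ is rational with denominator $q$, the pair is called \textbf{resonant}, and $F=X\cap\frac q{\beta-1}\Z$.

We call the pair \textbf{rigid} if every singular member of $\common(\beta,\gamma)$ is carried by $F$. Zhao \cite{Zhao} proved rigidity for irrational $\beta$ when $\gamma\in\Q\beta+\Q$ and the pair is not resonant, and when $\gamma=\beta^2$. These pairs lie on countably many curves. We prove rigidity for all pairs outside a set of Hausdorff dimension zero.

\subsection{Main results}

The bases are \textbf{multiplicatively independent} if $\log\gamma/\log\beta\notin\Q$. The main theorem treats all such pairs, except for pairs of integers.

\begin{theorem}\label{thm:main}
Let $\beta,\gamma>1$ be multiplicatively independent.
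\begin{enumerate}
\item[(i)] If at least one base is irrational, the pair is rigid.
\item[(ii)] If the bases are rational and not both integers, there is a finite set that carries every member of $\common(\beta,\gamma)$.
\end{enumerate}
\end{theorem}

The absolutely continuous case is known. Let $\exc$ be the set of positive roots of the polynomials $b^2-ub-v$ with integers $1\le v\le u$. For distinct noninteger bases, \cite[Theorem~1]{BY} and \cite[Theorem~1.1]{HW} give
\begin{equation}\label{eq:parry}
\nu_\beta=\nu_\gamma\quad\Longleftrightarrow\quad |\beta-\gamma|=1\ \text{ and }\ \min\{\beta,\gamma\}\in\exc .
\end{equation}
Rigidity therefore determines the whole of $\common(\beta,\gamma)$.

\begin{corollary}\label{cor:class}
For a pair as in Theorem~\ref{thm:main}(i), and for any other rigid pair with an irrational base,
$$
\common(\beta,\gamma)=
\begin{cases}
\operatorname{conv}\bigl(\{\delta_x:x\in F\}\cup\{\nu_\beta\}\bigr),&|\beta-\gamma|=1\text{ and }\min\{\beta,\gamma\}\in\exc,\\[3pt]
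\operatorname{conv}\{\delta_x:x\in F\},&\text{otherwise}.
\end{cases}
$$
\end{corollary}

Multiplicatively dependent bases $\beta<\gamma$ have the form
\begin{equation}\label{eq:dep}
\beta=\theta^m,\qquad\gamma=\theta^n,\qquad \theta>1,\quad 1\le m<n,\quad\gcd(m,n)=1,
\end{equation}
and then $\Q(\theta)=\Q(\beta,\gamma)$. Let $\mathcal N$ be the set of $\theta>1$ such that, for some $B$,
$$
\lim_{k\to\infty}\frac1k\log\min_P|P(\theta)|=-\infty,
$$
where $P$ ranges over the integer polynomials of degree at most $k$, with coefficients in $[-B,B]$ and $P(\theta)\ne0$. This set has Hausdorff dimension zero, by \cite[Theorem~1.8]{Hochman} applied to the maps $x\mapsto(x+i)/\theta$, $0\le i\le B$.

\begin{theorem}\label{thm:dep}
Assume \eqref{eq:dep} with $\theta$ irrational. Every member of $\common(\beta,\gamma)$ with zero entropy for one of the two maps is carried by $F$. The pair is rigid in each of the following cases.
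\begin{enumerate}
\item[(a)] $\theta$ is algebraic and, among its other conjugates, some $\theta'$ of largest modulus satisfies $|\theta'|\ge1$ or $\theta'^n-1\ne a(\theta'^m-1)$.
\item[(b)] $\theta$ is transcendental and $n\ge2m$.
\item[(c)] $\theta$ is transcendental and $\theta\notin\mathcal N$.
\end{enumerate}
\end{theorem}

For integer powers there are no exceptions.

\begin{corollary}\label{cor:powers}
The pair $(\beta,\beta^n)$ is rigid for every irrational $\beta>1$ and every integer $n\ge2$.
\end{corollary}

Thus the nonzero fixed points found in \cite{Zhao} for $n\ge3$ are the only obstruction to extending the theorem on squares. We do not prove that \emph{every} pair with an irrational base is rigid. Positive-entropy measures remain open for the dependent pairs not covered by (a)--(c).

\subsection{Previous work and proof strategy}

For two independent integers, the classification is Furstenberg's problem, which grew out of \cite{Furstenberg}. Rudolph \cite{Rudolph} and Johnson \cite{Johnson} solved it in positive entropy, and we add nothing to that case. Hochman and Shmerkin \cite[Corollary~1.11]{HS} extended the positive-entropy theorem to independent bases one of which is Pisot, and raised the problem of removing the Pisot condition. Fishbein \cite[Problem~1.1]{Fishbein} asked whether an integer and an independent noninteger can share a nonatomic ergodic measure, and excluded this under positive-entropy and specification assumptions.

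Theorem~\ref{thm:main} removes both the Pisot condition and the entropy condition whenever a base is not an integer. It settles Fishbein's problem, and it answers the two closing questions of \cite{Zhao} for independent pairs with an irrational base. The two theorems of \cite{Zhao} are special cases of ours; see Section~\ref{sec:scope}.

We start from Zhao's observations that $T_\gamma T_\beta$ and $T_\beta T_\gamma$ differ by finitely many translations, and that the mean translation is controlled by the first moment of the measure. Longer compositions give many couplings of a common invariant measure with itself by translations. We prove two upper bounds for the entropy of such couplings, and then construct couplings that violate them.

The first bound concerns translations nearly independent of the point translated. It follows from Hochman's inverse theorem \cite{Hochman}. It is a variant, on a range of scales, of a theorem of Tong \cite[Theorem~3.4]{Tong}, who applies the same block comparison to generic pairs of smooth circle maps. We use it to show that independent bases force zero entropy. The dense family of slopes in that step goes back to Furstenberg \cite{Furstenberg70}, and the linearization follows Hochman \cite{Hochman17}.

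The second bound concerns translations in a group of finite rank, and needs no Diophantine condition. It handles zero entropy for nonresonant and for transcendental bases. To bound entropy from below we use other absolute values on $\Q(\beta,\gamma)$, a device familiar from Bernoulli convolutions \cite{BV}.

Section~\ref{sec:prelim} fixes notation and basic estimates, and Section~\ref{sec:bounds} proves the two bounds. Section~\ref{sec:conj} introduces conjugate bases. Sections~\ref{sec:indep} and~\ref{sec:dep} prove the two theorems, and Section~\ref{sec:scope} describes what is left.

\section{Preliminaries}\label{sec:prelim}

Fix distinct bases and put
$$
T\coloneqq T_\beta,\quad S\coloneqq T_\gamma,\quad d(x)\coloneqq\lfloor\beta x\rfloor,\quad e(x)\coloneqq\lfloor\gamma x\rfloor,\quad K\coloneqq\Q(\beta,\gamma).
$$
A \textbf{word} is a finite, possibly empty, composition $W$ of $T$ and $S$. We write $Wx=b_Wx-c_W(x)$, where $b_W$ is the slope. Thus $c_T=d$, $c_S=e$ and $c_{WW'}=b_Wc_{W'}+c_W\circ W'$. In particular,
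\begin{equation}\label{eq:comm}
STx-TSx=\beta e(x)-\gamma d(x)+d(Sx)-e(Tx).
\end{equation}
By induction, $X$ splits into finitely many branches on which $c_W$ is constant, and $W$ maps each onto an interval $[0,\ell)$. A branch meeting $W^{-1}[\eps,1)$ is longer than $\eps/b_W$. Hence, for an interval $J$ of length at most $C/b_W$,
\begin{equation}\label{eq:branches}
c_W\text{ takes at most }C/\eps+2\text{ values on }J\cap W^{-1}[\eps,1).
\end{equation}

Logarithms are to base two, $H$ is Shannon entropy, and $I$ is mutual information. For a real random variable $x$, put
$$
[x]_n\coloneqq2^{-n}\lfloor2^nx\rfloor,\qquad H_n(x\mid\xi)\coloneqq H([x]_n\mid\xi).
$$
We use $H_n$ for probability measures too. Dyadic intervals of length $2^{-n}$ have \textbf{level} $n$.

Suppose that $A$ takes at most $2^l$ values given $\xi$. Suppose also that, with probability at least $1-\eta$, the variable $c$ lies in a set of at most $k$ elements determined by $\xi$. Then
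\begin{equation}\label{eq:info}
H(A\mid\xi,c)\ge H(A\mid\xi)-\log(k+1)-\eta l,
\end{equation}
as one sees by replacing $c$ with a dummy symbol when it leaves that set.

We call $\mu\in\common(\beta,\gamma)$ \textbf{reduced} if $\mu(\{0\})=0$ and some $s\in[0,1)$ has the following property: for every $\eps>0$ and all large $l$,
\begin{equation}\label{eq:cover}
\text{a set of measure $>1-\eps$ is covered by $2^{(s+\eps)l}$ intervals of length $2^{-l}$.}
\end{equation}
Reduced measures are singular, and it is enough to study them. A similar reduction appears in \cite[Section~2]{Tong}.

\begin{lemma}\label{lem:reduce}
Every singular $\mu\in\common(\beta,\gamma)$ is a countable convex combination of $\delta_0$ and reduced measures. If $h_\mu(T)=0$, then \eqref{eq:cover} holds with $s=0$.
\end{lemma}

\begin{proof}
Subtract the atom at zero, and let $D(x)\coloneqq\limsup_{r\to0}\log\mu(B(x,r))/\log r$. Outside the null set $T^{-1}\{0\}$ the map $T$ is locally affine, so invariance gives $D\circ T\le D$. Hence $D$ is almost everywhere invariant under $T$, and likewise under $S$.

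By the Shannon--McMillan--Breiman theorem, $D(x)\le h(x)/\log\beta$ almost everywhere, where $h(x)$ is the entropy of the $T$-ergodic component of $x$. Almost every component is singular, and $\nu_\beta$ is the only invariant probability with the maximal entropy $\log\beta$ \cite{Hofbauer}. Thus $D<1$ almost everywhere, and $D=0$ almost everywhere if $h_\mu(T)=0$.

Now restrict $\mu$ to the invariant sets $\{1-1/j\le D<1-1/(j+1)\}$. Property \eqref{eq:cover} follows because the points with $\mu(B(x,2^{-l}))\ge2^{-ul}$ are covered by $O(2^{ul})$ intervals of length $2^{-l}$.
\end{proof}

\emph{From now on, unless stated otherwise, $\mu$ is reduced, $s$ is as in \eqref{eq:cover}, and $z$ is a random point with law $\mu$.} Put $M\coloneqq\EE z>0$ and $\alpha\coloneqq h_\mu(T)/\log\beta$. By invariance,
\begin{equation}\label{eq:means}
\EE\, d(z)=(\beta-1)M,\qquad \EE\, e(z)=(\gamma-1)M.
\end{equation}
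We need estimates that are uniform across scales.

\begin{lemma}\label{lem:scales}
\begin{enumerate}
\item[(i)] $H_n(z)=\alpha n+o(n)$. By symmetry, $\alpha=h_\mu(S)/\log\gamma$ as well.
\item[(ii)] Uniformly over words $W,W'$ with $b_{W'}\le2b_W$,
$$
H_l\bigl(Wz\mid c_W(z),c_{W'}(z)\bigr)\ge\alpha l-o(l).
$$
\item[(iii)] Let $\eps>0$ and let $l$ be large. For every $i\ge0$ there is a union $G_i$ of intervals of level $i+l$, with $\mu(G_i)>1-\eps$, such that each interval of level $i$ contains at most $2^{(s+\eps)l}$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $\xi_k\coloneqq c_{T^k}(z)$ carries the same information as the first $k$ digits of $z$. Put $k(n)\coloneqq\lceil n/\log\beta\rceil$ and $\eta_\eps\coloneqq\mu([0,\eps))$, so that $\eta_\eps\to0$ as $\eps\to0$.

(i) We have $H_n(z\mid\xi_{k(n)})\le1$. Conversely, \eqref{eq:branches} gives
$$
H(\xi_{k(n)}\mid[z]_n)\le O(\log(1/\eps))+O(\eta_\eps n)
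$$
for every small $\eps$, so the left side is $o(n)$. Finally, $H(\xi_k)=kh_\mu(T)+o(k)$.

(ii) Given the first $k$ digits, the next $k(l)$ digits have entropy at least $k(l)h_\mu(T)$. With the last display this gives $H_l(T^kz\mid\xi_k)\ge\alpha l-o(l)$, uniformly in $k$. Take $k=k(n)$. Given $\xi_k$, the variable $[z]_n$ takes at most two values, and $[z]_{n+l}$ determines $[T^kz]_l$ up to $O(1)$ choices. Therefore
$$
H_{n+l}(z\mid[z]_n)\ge\alpha l-o(l)\quad\text{uniformly in }n.
$$
Let $n=\lfloor\log b_W\rfloor$. By \eqref{eq:branches} and \eqref{eq:info}, conditioning also on $c_W(z),c_{W'}(z)$ costs at most $O(\log(1/\eps))+2\eta_\eps l$ for every small $\eps$. Given $c_W(z)$, the variable $[Wz]_l$ determines $[z]_{n+l}$ up to $O(1)$ choices, and (ii) follows.

(iii) Take a set given by \eqref{eq:cover} for $\eps/2$, and remove from it an interval $[0,\eps')$ with $\eta_{\eps'}<\eps/2$. Call the result $E$. Let $G_i$ be the union of the intervals of level $i+l$ that meet $T^{-k(i)}E$. By \eqref{eq:branches}, the part of $T^{-k(i)}E$ in an interval of level $i$ lies in $O(1/\eps')$ copies of $E$ scaled by $\beta^{-k(i)}\le2^{-i}$. This gives the bound for large $l$.
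\end{proof}

If $\alpha=0$, then $H(d(z)\mid Tz)=H(e(z)\mid Sz)=0$. In that case $T$ and $S$ are invertible modulo $\mu$-null sets.

The next lemma supplies most of our lower bounds for entropy.

\begin{lemma}\label{lem:coins}
Let $\kappa_1,\dots,\kappa_N\in\{0,1\}$ be fair coins, independent of each other and of $z$, and let $y$ be a function of $z$ and the coins. Let $E_i$ be an event determined by $z,\kappa_1,\dots,\kappa_{i-1}$. Suppose that on $E_i$ these variables together with $y$ determine $\kappa_i$. Then $H(y\mid z)\ge\sum_i\PP(E_i)$.
\end{lemma}

\begin{proof}
We have $H(y\mid z)=\sum_iI(y;\kappa_i\mid z,\kappa_1,\dots,\kappa_{i-1})$, and the $i$th term is at least $\PP(E_i)$.
\end{proof}

Fixed points arise from the identity
\begin{equation}\label{eq:convex}
|au+(1-a)u'|^2=a|u|^2+(1-a)|u'|^2+a(a-1)|u-u'|^2\qquad(u,u'\in\mathbb C).
\end{equation}

\begin{lemma}\label{lem:convex}
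If $w:X\to\mathbb C$ is bounded and Borel, and $w\circ S=a\,w\circ T+(1-a)w$ almost everywhere, then $w\circ T=w\circ S=w$ almost everywhere.
\end{lemma}

\begin{proof}
The three functions have the same norm in $L^2(\mu)$, and $a\notin\{0,1\}$. Integrate \eqref{eq:convex} with $u=w\circ T$ and $u'=w$.
\end{proof}

\section{Two entropy bounds for translations}\label{sec:bounds}

A \textbf{component} of level $k$ of a probability on $[0,1)$ is its normalized restriction to an interval of level $k$, rescaled to $[0,1)$. The interval is chosen at random according to its mass. Hochman's inverse theorem \cite[Theorem~2.7]{Hochman} reads as follows.

\emph{For $\eps>0$ and $l\ge2$ there is $\delta>0$ with this property for all large $L$. If probabilities $\nu,\rho$ on $[0,1)$ satisfy $H_L(\nu*\rho)<H_L(\nu)+\delta L$, then there are disjoint $\mathcal U,\mathcal A\subset\{1,\dots,L\}$ with $|\mathcal U\cup\mathcal A|>(1-\eps)L$ such that:}
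\begin{itemize}
\item \emph{for $k\in\mathcal U$, a component of $\nu$ of level $k$ has $H_l>(1-\eps)l$ with probability $>1-\eps$;}
\item \emph{for $k\in\mathcal A$, a component of $\rho$ of level $k$ has $H_l<\eps l$ with probability $>1-\eps$.}
\end{itemize}

It yields the first bound. For $p=0$, compare \cite[Theorem~3.4]{Tong}.

\begin{proposition}\label{prop:indep}
For each $n$ in an infinite set of positive integers, let $x,y$ be random variables with law $\mu$, let $t\coloneqq y-x$, and let $p\in\{0,n\}$. Then
$$
H_{p+n}\bigl(x\mid[x]_p,[t]_{p+n}\bigr)\ge\alpha n-o(n)
\quad\Longrightarrow\quad
H_{p+n}\bigl(t\mid[x]_p,[t]_p\bigr)=o(n).
$$
In particular, $H_n(x\mid[t]_n)\ge\alpha n-o(n)$ implies $H_n(t)=o(n)$.
\end{proposition}

\begin{proof}
Fix $0<\eta<1-s$. By Lemma~\ref{lem:scales}(iii), there are $l\ge2$ and sets $G_i$ with $\mu(G_i)>1-\eta$ that occupy at most half of each interval of level $i$. Put $\eps\coloneqq\min\{\eta,1/(10l)\}$, take $\delta$ from the inverse theorem, and fix a large $L$. Below, $i$ runs through $p,p+L,\dots,p+n-L$. An incomplete last block changes the entropies by $O(L)$ and can be ignored.

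Let $\mathcal F_i\coloneqq([x]_i,[t]_i)$. Let $\nu_i$ and $\rho_i$ be the conditional laws of $2^i(x-[x]_i)$ and $2^i(t-[t]_i)$ given $\mathcal F_i$. The hypothesis, Lemma~\ref{lem:scales}(i) and the chain rule give
\begin{equation}\label{eq:mutual}
\sum_iI\bigl([x]_{i+L};[t]_{i+L}\mid\mathcal F_i\bigr)\le I\bigl([x]_{p+n};[t]_{p+n}\mid[x]_p\bigr)=o(n).
\end{equation}
They also give $\sum_i\EE H_L(\nu_i)\ge\alpha n-o(n)$.

By \eqref{eq:mutual} and Pinsker's inequality, the conditional joint law of $[x]_{i+L}$ and $[t]_{i+L}$ is on average within $o(1)$ of the product of its marginals. Entropy is uniformly continuous on a fixed finite alphabet, and $\mathcal F_i$ determines $[y]_i$ up to two choices. Therefore
\begin{align*}
\sum_i\EE H_L(\nu_i*\rho_i)&\le\sum_iH_{i+L}(y\mid\mathcal F_i)+O(n/L)+o(n)\\
&\le\sum_iH_{i+L}(y\mid[y]_i)+O(n/L)+o(n)=\alpha n+O(n/L)+o(n).
\end{align*}
The differences $H_L(\nu_i*\rho_i)-H_L(\nu_i)$ are bounded below by an absolute constant, and their expected sum is at most $O(n/L)+o(n)$. By Markov's inequality, the cases in which the difference is at least $\delta L$ contribute $O(n/(\delta L))+o(n)$ to $\sum_i\EE H_L(\rho_i)$.

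In all other cases the inverse theorem provides $\mathcal U$ and $\mathcal A$. The mean of $H_l$ over the components of $\rho_i$ of level $k$ is $H_{k+l}(\rho_i)-H_k(\rho_i)$. Summing over $k$ and dividing by $l$, we get
$$
H_L(\rho_i)\le|\mathcal U|+3\eps L+l.
$$
A distribution on $2^l$ points that gives mass at least $3/4$ to half of them has entropy less than $l-1/10$. So $k\in\mathcal U$ forces $\PP(x\notin G_{i+k}\mid\mathcal F_i)\ge1/8$, and hence $\EE|\mathcal U|\le8\eta L$. Using \eqref{eq:mutual} once more,
\begin{align*}
H_{p+n}(t\mid[x]_p,[t]_p)&\le H_{p+n}(t\mid[x]_{p+n},[t]_p)+o(n)\le\sum_i\EE H_L(\rho_i)+o(n)\\
&\le\bigl(11\eta+l/L+O(1/(\delta L))\bigr)n+o(n).
\end{align*}
Let $n\to\infty$, then $L\to\infty$, then $\eta\to0$.
\end{proof}

Let $W$ be a word, and let $W'$ be a random word of the same slope, independent of $z$. The difference $W'z-Wz$ is determined by $c_W(z)$ and $c_{W'}(z)$. So Lemma~\ref{lem:scales}(ii) and Proposition~\ref{prop:indep} give
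\begin{equation}\label{eq:words}
H_n(W'z-Wz)=o(n),
\end{equation}
however $W$ and $W'$ depend on $n$.

The second bound rests on the fact that bounded integer combinations of $r$ real numbers occupy few scales, wherever those scales lie. For subset sums, a count of this kind is due to Goemans; see \cite{Radzik}.

\begin{proposition}\label{prop:rank}
For $C\ge1$ and $\eps>0$ there is $C'=C'(\mu,C,\eps)$ with the following property. Let $r,N\ge1$ and $v_1,\dots,v_r\in\R$. Suppose that the law of $y$ is at most $C\mu$ and that, given $x$, the variable $y$ lies in a translate of $\{\sum n_iv_i:n_i\in\Z,\ |n_i|\le N\}$. Then
$$
H(y\mid x)\le(s+\eps)\,r\log(6rN)+C'r.
$$
\end{proposition}

\begin{proof}
Put $\psi(\mathbf n)\coloneqq\sum n_iv_i$ on $\R^r$, and let $B$ be the set of integer vectors of Euclidean norm at most $R\coloneqq2rN$. Given $x$, differences of possible values of $y$ lie in $\psi(B)$.

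Starting from $V_0\coloneqq0$, choose $\mathbf n_i\in B\setminus V_{i-1}$ minimizing $|\psi|$, and put $V_i\coloneqq V_{i-1}+\R\mathbf n_i$. Define
$$
h_i\coloneqq\operatorname{dist}(\mathbf n_i,V_{i-1}),\qquad u_i\coloneqq R\|\psi|_{V_i}\|,\qquad \ell_i\coloneqq\max\{u_{i-1},|\psi(\mathbf n_i)|\}.
$$
Then $h_i\le R$ and $\prod h_i=|\det(\mathbf n_1,\dots,\mathbf n_r)|\ge1$. On the unit normal to $V_{i-1}$ in $V_i$ we have $|\psi|\le2\ell_i/h_i$, so $u_i\le3R\ell_i/h_i$.

For $\mathbf n\in B$ with $\psi(\mathbf n)\ne0$, take the least $i$ with $|\psi(\mathbf n)|\le u_i$. Then $|\psi(\mathbf n)|>u_{i-1}$, so $\mathbf n\notin V_{i-1}$ and $|\psi(\mathbf n)|\ge\ell_i$. Thus all nonzero values of $|\psi|$ on $B$ lie in the windows $[\ell_i,3R\ell_i/h_i]$ with $\ell_i>0$. Their total logarithmic length is at most $r\log(3R)$.

Now write $H(y\mid x)=\sum_{j\ge0}H_{j+1}(y\mid[y]_j,x)$. The indices $j$ for which $[2^{-j-1},2^{-j}]$ meets a window form at most $r$ runs, of total length at most $r\log(3R)+2r$. Lemma~\ref{lem:scales}(iii), applied with $\eps/(C+1)$, shows that a run of length $l$ contributes at most $(s+\eps)l+O(1)$.

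The other indices form at most $r+1$ runs. If $j,\dots,j'-1$ belong to such a run, then possible values of $y$ in one interval of level $j$ are less than $2^{-j'}$ apart. So each of these runs contributes at most one bit.
\end{proof}

\section{Conjugate bases}\label{sec:conj}

We show that the expansions of a typical point in the two bases also agree in other completions of $K$.

\begin{proposition}\label{prop:conj}
Let $|\cdot|_v$ be an absolute value on $K$, with completion $K_v$. Assume one of the following.
\begin{enumerate}
\item[(i)] $\max\{|\beta|_v,|\gamma|_v\}>1$, and the bases are algebraic or satisfy \eqref{eq:dep} with $\theta\notin\mathcal N$.
\item[(ii)] $\min\{|\beta|_v,|\gamma|_v\}<1$, the bases are algebraic, and $\alpha=0$.
\end{enumerate}
Then there is a bounded Borel map $f:X\to K_v$ such that, almost everywhere,
\begin{equation}\label{eq:conj}
f\circ T=\beta f-d,\qquad f\circ S=\gamma f-e.
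\end{equation}
In case (i) with $|\beta|_v>1$ one can take $f=\sum_{i\ge1}\beta^{-i}\,d\circ T^{i-1}$, and symmetrically if $|\gamma|_v>1$.
\end{proposition}

\begin{proof}
In case (i), assume $|\beta|_v>1$ and define $f$ by the series. The first identity is immediate. If the second fails, then $|\gamma f-e-f\circ S|_v\ge2\delta>0$ on a set $E$ of positive measure.

Consider the words $U_0\coloneqq T^LS$ and $U_1\coloneqq ST^L$, of slope $b\coloneqq\beta^L\gamma$. Since $c_{T^L}=\beta^Lf-f\circ T^L$,
$$
|c_{U_0}|_v,\ |c_{U_1}|_v\le C|\beta|_v^L,\qquad c_{U_1}-c_{U_0}=\beta^L(\gamma f-e-f\circ S)+O(1),
$$
with constants independent of $L$. Fix $L$ so large that $|c_{U_1}-c_{U_0}|_v\ge\delta|\beta|_v^L$ on $E$ and $|b|_v>1+2C/\delta$.

For fair coins $\kappa_1,\dots,\kappa_N$, put $z_0\coloneqq z$ and $z_i\coloneqq U_{\kappa_i}z_{i-1}$. Then
$$
z_N=b^Nz-\sum_{i=1}^Nb^{N-i}c_{U_{\kappa_i}}(z_{i-1}).
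$$
Suppose that two coin sequences first differ at $i$ and that $z_{i-1}\in E$. The difference of the two sums then has absolute value at least
$$
|b|_v^{N-i}|\beta|_v^L\Bigl(\delta-\frac{2C}{|b|_v-1}\Bigr)>0.
$$
By Lemma~\ref{lem:coins}, the variable $t\coloneqq z_N-U_0^Nz$ satisfies $H(t)\ge H(z_N\mid z)\ge\mu(E)N$.

A difference of two values of $t$ is an integer polynomial in $\beta,\gamma$ of degree $O(N)$ with bounded coefficients. Under \eqref{eq:dep} it is also such a polynomial in $\theta$. By Liouville's inequality, or because $\theta\notin\mathcal N$, there is an integer $A$ such that distinct values of $t$ are at least $2^{-AN}$ apart for infinitely many $N$. For these $N$ we have $H_{AN}(t)\ge\mu(E)N$, contrary to \eqref{eq:words}.

In case (ii), assume $|\beta|_v<1$. Repeat the argument with $T$ replaced by
$$
T^{-1}x=\beta^{-1}x-\tilde d(x),\qquad \tilde d\coloneqq-\beta^{-1}d\circ T^{-1}.
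$$
In place of \eqref{eq:words} use the trivial bound $H_n(t)\le2H_n(z)+O(1)=o(n)$. The resulting identity $f\circ T^{-1}=\beta^{-1}f-\tilde d$ is equivalent to the first one in \eqref{eq:conj}.
\end{proof}

For an archimedean absolute value this already gives fixed points.

\begin{corollary}\label{cor:conj}
Let $\sigma:K\to\mathbb C$ be an embedding other than the inclusion. If Proposition~\ref{prop:conj} applies to $|\cdot|_v=|\sigma(\cdot)|$, then $\mu(F)=1$.
\end{corollary}

\begin{proof}
Write $\beta'\coloneqq\sigma\beta$ and $\gamma'\coloneqq\sigma\gamma$, and regard $f$ as complex valued. Integrating \eqref{eq:conj} gives
$$
(\beta'-1)\int f\dd\mu=(\beta-1)M,\qquad(\gamma'-1)\int f\dd\mu=(\gamma-1)M.
$$
As $M>0$, we get $\gamma'-1=a(\beta'-1)$. In particular $\beta'\ne\beta$, since $\sigma$ is not the inclusion. The function $w(x)\coloneqq f(x)-x$ satisfies
$$
w(Tx)-w(x)=(\beta'-1)f(x)-(\beta-1)x,
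$$
and $w(Sx)-w(x)$ is $a$ times this. By Lemma~\ref{lem:convex} both differences vanish. Hence $w(x)=(\beta-\beta')x/(\beta'-1)$ almost everywhere, and the invariance of $w$ says that $Tx=Sx=x$.
\end{proof}

\section{Multiplicatively independent bases}\label{sec:indep}

We first rule out positive entropy.

\begin{proposition}\label{prop:positive}
If the bases are multiplicatively independent, then $\alpha=0$.
\end{proposition}

\begin{proof}
Let $n$ be large and even. The ratios $\gamma^j/\beta^i$ with $i,j\ge1$ are dense in $(0,\infty)$. Choose $2^n$ pairs $(i,j)$ whose ratios lie in $[1,1+2^{-n}]$ and are at least $2^{-2n-1}$ apart. Pick one uniformly, independently of $z$, and put
$$
\omega\coloneqq\gamma^j/\beta^i,\quad x\coloneqq T^iz,\quad y\coloneqq S^jz,\quad g\coloneqq\bigl(i,j,c_{T^i}(z),c_{S^j}(z)\bigr).
$$
Then $t\coloneqq y-x=(\omega-1)x+c$, where $c$ is a function of $g$. By Lemma~\ref{lem:scales},
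\begin{equation}\label{eq:memory}
H_l(x\mid g)=\alpha l+o(l)\quad\text{uniformly in }n.
\end{equation}
Up to $O(1)$ choices, $g$ determines $[t]_n$, and $(g,[x]_n)$ determines $[t]_{2n}$. By \eqref{eq:memory}, Proposition~\ref{prop:indep} therefore applies with $p=0$ and with $p=n$. Adding the two conclusions gives
\begin{equation}\label{eq:tsmall}
H_{2n}(t\mid[x]_n)=o(n).
\end{equation}

Let $x'$ be a conditionally independent copy of $x$ given $g$. Put $t'\coloneqq(\omega-1)x'+c$ and $\xi\coloneqq([x]_n,[x']_n)$. By \eqref{eq:memory}, $I(g;\xi)\le2I(g;[x]_n)=o(n)$. With \eqref{eq:tsmall}, this gives
\begin{equation}\label{eq:slope}
H(\omega\mid\xi,[t]_{2n},[t']_{2n})\ge n-o(n).
\end{equation}
On the other hand,
$$
t-t'=(\omega-1)([x]_n-[x']_n)+O(2^{-2n}).
$$
On the event $E\coloneqq\{|[x]_n-[x']_n|\ge2^{-n/2}\}$, the conditioning variables in \eqref{eq:slope} therefore leave only $O(2^{n/2})$ values for $\omega$. Hence $\PP(E)\to0$. Off $E$, the point $x'$ determines $[x]_{n/2}$ up to $O(1)$ choices. So $H_{n/2}(x\mid g)=H_{n/2}(x\mid g,x')=o(n)$, and \eqref{eq:memory} gives $\alpha=0$.
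\end{proof}

The zero-entropy case does not use independence.

\begin{proposition}\label{prop:zero}
If at least one base is irrational and $\alpha=0$, then $\mu(F)=1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:reduce} we may take $s=0$. The map $\Phi\coloneqq ST(TS)^{-1}$ is invertible and preserves $\mu$. By \eqref{eq:comm}, $\Phi x-x$ takes finitely many values, all in $\Z+\Z\beta+\Z\gamma$.

\emph{Nonresonant bases.} Choose a nonzero $\Q$-linear map $\phi:\Q+\Q\beta+\Q\gamma\to\Q$ with $\phi(1)=0$. By \eqref{eq:comm} and \eqref{eq:means},
$$
\int\phi(\Phi x-x)\dd\mu(x)=M\bigl(\phi(\beta)(\gamma-1)-\phi(\gamma)(\beta-1)\bigr).
$$
This is nonzero because $a\notin\Q$. The integrand sums to zero over every periodic orbit of $\Phi$. By the ergodic theorem, the nonperiodic points therefore have measure $c>0$. If $j$ is uniform in $\{1,\dots,N\}$ and independent of $z$, then $H(\Phi^jz\mid z)\ge c\log N$. Proposition~\ref{prop:rank} with $r=3$ bounds this entropy by $o(\log N)$. So this case cannot occur.

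\emph{Resonant algebraic bases.} Here $\gamma=a\beta+1-a$ with $a\in\Q$, and $K\ne\Q$. Take an embedding $\sigma$ other than the inclusion. If $|\sigma\beta|=1$, then \eqref{eq:convex} gives $|\sigma\gamma|^2=1+a(a-1)|\sigma\beta-1|^2\ne1$. So the two moduli are not both one, and Corollary~\ref{cor:conj} applies.

\emph{Resonant transcendental bases.} Put $u\coloneqq e-ad$, a function with rational values. Then
$$
Sx=aTx+(1-a)x-u(x),\qquad STx-TSx\in\beta u(x)+\Q.
$$
If $u=0$ almost everywhere, Lemma~\ref{lem:convex} with $w(x)=x$ finishes the proof. Otherwise $\Phi x-x$ has a constant value $t_0\in(\Q\beta+\Q)\setminus\Q$ on a set $E$ of positive measure and diameter less than $|t_0|$. Let $J$ exchange $E$ and $E+t_0$ by translation and fix all other points. Then $J$ preserves $\mu$.

Since $a>0$ and $a\ne1$, some prime $p$ has $|a|_p\ne1$. On $\Q[\beta]$ consider the Gauss norm
$$
\Bigl\|\sum c_i\beta^i\Bigr\|\coloneqq\max_i|c_i|_pR^i,
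$$
which is multiplicative and ultrametric. Take $R$ large, with $\log R/\log p$ irrational. Then $\|\beta\|=R$, $\|\gamma\|=|a|_pR$ and $\|t_0\|$ all exceed one. The numbers $\|\beta^i\gamma^j\|$ are pairwise distinct, and $\|c_W\|\le\|b_W\|$ for every word $W$.

The map $J_W\coloneqq WJW^{-1}$ preserves $\mu$, and
\begin{equation}\label{eq:JW}
J_W(Wx)-Wx=b_W(Jx-x)-c_W(Jx)+c_W(x).
\end{equation}
So $J_W$ moves a set of measure $2\mu(E)$, and each of its nonzero displacements has norm exactly $\|b_Wt_0\|$.

List the $k^2$ words $T^iS^j$, $0\le i,j<k$, in order of decreasing $\|b_W\|$. Starting from $z$, apply or omit each $J_W$ in turn according to a fair coin, and call the result $y$. It has law $\mu$. By the ultrametric inequality, later displacements cannot cancel an earlier nonzero one. Lemma~\ref{lem:coins} gives
$$
H(y\mid z)\ge2\mu(E)k^2.
$$
Let $q$ be the denominator of $a$. By \eqref{eq:JW}, $q^k(y-z)$ is an integer polynomial in $\beta$ of degree less than $2k$, with coefficients of size $2^{O(k)}$. Proposition~\ref{prop:rank} with $r=2k$ gives $H(y\mid z)=o(k^2)$, a contradiction.
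\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:class}]
Part (i) follows from Lemma~\ref{lem:reduce} and Propositions~\ref{prop:positive} and~\ref{prop:zero}.

The maps have finitely many affine branches, so both parts of the Lebesgue decomposition of a common invariant measure are again common invariant measures \cite[Lemma~2.1]{Zhao}. A nonzero absolutely continuous part is a multiple of $\nu_\beta$ and of $\nu_\gamma$. This is impossible when exactly one base is an integer, because $T_b$ preserves $\lambda$ only for integer $b$. Otherwise \eqref{eq:parry} applies. This proves the corollary. As $\exc$ contains no rational number, it also shows that all measures in part (ii) are singular.

For (ii), let $Q>1$ be the product of the primes dividing the denominator of $\beta$ or of $\gamma$. Consider the solenoid
$$
\Omega\coloneqq\Bigl(\R\times\prod_{p\mid Q}\Q_p\Bigr)\Big/\Z[1/Q].
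$$
We use the one-dimensional case of Berend's theorem \cite{Berend}. Let two elements of $\Z[1/Q]$ be multiplicatively independent, and suppose that at each of the places $\infty$ and $p\mid Q$ one of them has absolute value greater than one. Then every proper closed subset of $\Omega$ that both multiplications map into itself is finite.

For $p\mid Q$, let $f_p:X\to p\Z_p$ be the series in Proposition~\ref{prop:conj}(i); it does not depend on the measure. Let $Z$ be the set of $x$ such that every $f_p$ satisfies \eqref{eq:conj} at $Wx$ for every word $W$. Then $Z$ contains $0$, carries every reduced measure, and is mapped into itself by $T$ and $S$.

The map $x\mapsto(x,(f_p(x))_p)$ from $Z$ to $\Omega$ is injective, because $[0,1)\times\prod\Z_p$ is a fundamental domain. By \eqref{eq:conj} it turns $T$ and $S$ into multiplication by $\beta$ and $\gamma$. Its range lies in the image of $[0,1]\times\prod p\Z_p$, which is a proper compact subset of $\Omega$. By Berend's theorem the closure of the range is finite, and so is $Z$.
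\end{proof}

\section{Powers of a common base}\label{sec:dep}

In this section we assume \eqref{eq:dep} with $\theta$ irrational. A measure of zero entropy is singular, and its reduced parts have zero entropy. So the first assertion of Theorem~\ref{thm:dep} follows from Proposition~\ref{prop:zero}. Case (c) is Corollary~\ref{cor:conj} for the embedding $\theta\mapsto\theta+1$. Two cases remain.

\begin{proof}[Proof of Theorem~\ref{thm:dep}(a)]
Let $\sigma$ be the embedding with $\sigma\theta=\theta'$, and put $\beta'\coloneqq\sigma\beta$ and $\gamma'\coloneqq\sigma\gamma$. If $|\theta'|>1$, Corollary~\ref{cor:conj} applies. Assume $|\theta'|\le1$; we show that no reduced measure exists. We have
\begin{equation}\label{eq:off}
\gamma'-1\ne a(\beta'-1),
\end{equation}
by hypothesis if $|\theta'|<1$ and by \eqref{eq:convex} if $|\theta'|=1$. Below, $\tau$ runs over the embeddings of $K$ other than the inclusion, so $|\tau\theta|\le|\theta'|$.

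For each finite place $v$ with $|\theta|_v>1$, take $f_v$ from Proposition~\ref{prop:conj}(i); it satisfies $|f_v|_v\le1$. Call $x$ and $y$ \textbf{linked} if $y-x\in\Z[\theta]$ and $f_v(y)-f_v(x)=y-x$ for all these $v$. This is an equivalence relation, and linked points differ by an element of the ring of integers $\mathcal O$ of $K$. By \eqref{eq:conj}, off a null set $T$ preserves the relation, and $Wx$ is linked to $W'x$ when $b_W=b_{W'}$. Taking norms shows that, for $R\ge1$,
\begin{equation}\label{eq:norm}
t\in\mathcal O\setminus\{0\},\quad \max_\tau|\tau t|\le R\quad\Longrightarrow\quad|t|\ge R^{-[K:\Q]}.
\end{equation}

\emph{The case $|\theta'|=1$.} The words $T^n$ and $S^m$ have the same slope. Put $\omega\coloneqq\theta'^{mn}\ne1$. By \eqref{eq:means} and \eqref{eq:off},
$$
\Delta\coloneqq\int\sigma(c_{T^n}-c_{S^m})\dd\mu=(\omega-1)M\Bigl(\frac{\beta-1}{\beta'-1}-\frac{\gamma-1}{\gamma'-1}\Bigr)\ne0.
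$$
Let $U_0^L$ be a product of $L$ factors, each $T^n$ or $S^m$, and let $U_1^L$ make the opposite choice in each position. The mean of $\sigma(c_{U_0^L}-c_{U_1^L})$ is $\Delta\sum_{i<L}\pm\omega^i$, and we may choose the signs. Aligning either the real or the imaginary parts makes its modulus at least $|\Delta|L/2$. All the functions $\tau c_{U^L_0}$ and $\tau c_{U^L_1}$ are bounded by $CL$. Hence, for some $c>0$ independent of $L$,
$$
|\sigma(c_{U_0^L}-c_{U_1^L})|\ge cL\quad\text{on a set of measure at least }c.
$$

Fix an integer $A>1+2C/c$. For $L=A^{N-1},A^{N-2},\dots,1$ in turn, apply $U_0^L$ or $U_1^L$ according to a fair coin. Let $W'$ be the resulting word, let $W$ be its value when all coins are zero, and put $t\coloneqq W'z-Wz$. Under $\sigma$, a discrepancy of size $cL$ cannot be cancelled by the later blocks, whose total effect is at most $2CL/(A-1)$. Lemma~\ref{lem:coins} gives $H(t)\ge cN$.

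Almost surely $t\in\mathcal O$ and $\tau t=O(A^N)$. By \eqref{eq:norm}, the values of $t$ are $2^{-O(N)}$-separated. This contradicts \eqref{eq:words}.

\emph{The case $|\theta'|<1$.} Let $(z_i)_{i\ge0}$ be the stationary Markov chain in which $(z_i,z_{i+1})$ has the law of $(TSz,STz)$. By the ergodic theorem, $\tau(z_i-z_0)/i$ converges almost surely. A shift-invariant function of a stationary Markov chain is almost surely a function of the initial state, so we may write the limit as $w_\tau(z_0)$. By \eqref{eq:comm}, \eqref{eq:means} and \eqref{eq:off},
\begin{equation}\label{eq:drift}
\EE\,w_\sigma(z_0)=M\bigl((\beta'-1)(\gamma-1)-(\gamma'-1)(\beta-1)\bigr)\ne0.
\end{equation}

Let $R$ be a large integer, and let $j$ be uniform in $\{1,\dots,R\}$ and independent of the chain. For large $k$, put
$$
N\coloneqq\lfloor|\beta'|^{-k}\rfloor,\qquad x\coloneqq T^kz_0,\qquad y\coloneqq T^kz_{jN},\qquad t\coloneqq y-x.
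$$
The points $x,y$ have law $\mu$ and are linked, so $t\in\mathcal O$. As $\tau c_{T^k}$ is bounded uniformly in $k$,
$$
\tau t=(\tau\beta)^k\,\tau(z_{jN}-z_0)+O(1)=O(R).
$$
Here and below, constants are independent of $k$ and $R$. By \eqref{eq:norm}, $H(t)=H_l(t)$ for $l\coloneqq\lceil C\log R\rceil$ with a suitable $C$.

Choose $k=k(R)$ so large that, with probability at least $1-1/R$,
\begin{equation}\label{eq:pinned}
\tau t=jN(\tau\beta)^kw_\tau(z_0)+O(1)\quad\text{for all }\tau,
\end{equation}
and each $w_\tau(z_0)$ is within $1/R$ of its conditional expectation given $c_{T^k}(z_0)$. The latter is possible by martingale convergence.

Since $\mathcal O$ is a lattice in $K\otimes\R$ and $|t|<1$, on this event $t$ lies in a set of $O(1)$ elements determined by $j$ and $c_{T^k}(z_0)$. Lemma~\ref{lem:scales}(ii) and \eqref{eq:info} give $H_l(x\mid t)\ge\alpha l-o(l)$. So $H(t)=o(\log R)$ by Proposition~\ref{prop:indep}.

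However, by \eqref{eq:drift} and \eqref{eq:pinned} with $\tau=\sigma$, the pair $(t,z_0)$ determines $j$ up to $O(1)$ choices with probability at least some fixed $c>0$. Hence $H(t)\ge I(t;j\mid z_0)\ge c\log R-O(1)$, a contradiction.
\end{proof}

For (b), put $\Lambda\coloneqq\Z[\theta,\theta^{-1}]$. The next lemma is the only place where $n\ge2m$ is used. Its proof adapts the rotation argument of \cite[Section~4]{Zhao}.

\begin{lemma}\label{lem:active}
Let $\theta$ be transcendental and $n\ge2m$. Let $E\subset\R$ be a Borel set with $E+\Lambda=E$. If $d=0$ almost everywhere on $E\cap X$, then $\mu(E)=0$.
\end{lemma}

\begin{proof}
We have $Wx\in b_WE$ exactly when $x\in E$, so $W_*(\mu|_E)=\mu|_{b_WE}$. In particular, $ST$ and $TS$ send $\mu|_E$ to the same measure.

Let $R$ be rotation by $\beta$ modulo one, and put $\eta_i\coloneqq(TS)_*(\mu|_{E\cap\{e=i\}})\le\mu$. By \eqref{eq:comm}, $\sum_iR^i_*\eta_i=\sum_i\eta_i$. Hence the singular measure $\sum_i\sum_{0\le j<i}R^j_*\eta_i$ is invariant under an irrational rotation, and so it is zero.

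Thus $e=0$ almost everywhere on $E$. There $x<1/\gamma\le\beta^{-2}$, so $d(Tx)=0$. It follows that $\beta E$ also satisfies the hypothesis. By induction, all digits of almost every $x\in E$ vanish. Since $\mu(\{0\})=0$, we get $\mu(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dep}(b)]
Again we show that no reduced measure exists. Since $\gcd(m,n)=1$, there is $j_0$ such that each $j\ge j_0$ has a word $W$ with $b_W\gamma=\theta^j$. By \eqref{eq:comm}, $WTSz-WSTz$ is an integer polynomial in $\theta$ of degree at most $j$, and its coefficient of $\theta^j$ is $d(z)\ge0$.

Let \textbf{chain $j$} be the stationary Markov chain whose consecutive states have the law of $(WSTz,WTSz)$. Call a step \textbf{rising} if the coefficient of $\theta^j$ in its increment is positive. Let $\pi_{j,N}(x)$ be the expected proportion of rising steps among the first $N$, starting from $x$. By the ergodic theorem, $\pi_{j,N}$ converges almost everywhere, and a rising step almost surely starts in the set $A_j$ where the limit is positive.

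We claim that $\mu$ is absolutely continuous with respect to the sum of the $\Lambda$-translates of $\mu|_{A_j}$. If not, some $\Lambda$-invariant Borel set $E$ has $\mu(E)>0$ and $\mu(E\cap A_j)=0$. Then $d=0$ almost everywhere on $(b_W\beta\gamma)^{-1}E$. This set has measure $\mu(E)$, contrary to Lemma~\ref{lem:active}.

Consequently, for each $j$, almost all of $X$ is covered by countably many Borel sets $B$ with the following property. There are $t_B\in\Lambda$ and $C_B\ge1$ such that the translate of $\mu|_B$ by $t_B$ is at most $C_B\mu$, and
$$
\pi_{j,N}(x+t_B)\ge1/C_B\qquad(x\in B,\ N\ge C_B).
$$

Fix $r>j_0$ and let $N$ be large. Starting from $z$, we perform stages $j=r,r-1,\dots,j_0$. Stage $j$ uses one of the sets $B$, chosen in advance, and fails if the current point is outside $B$. Otherwise it translates the point by $t_B$ and runs chain $j$ for an independent uniform number of steps in $\{1,\dots,N\}$. It succeeds if the last step is rising.

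The sets can be chosen so that, on the event that all stages so far have succeeded, the unnormalized law of the current point is at most $C\mu$ and has mass at least $c$. Here $C,c>0$ depend on the stage and on $r$, but not on $N$. Indeed, suppose this holds before stage $j$. Finitely many sets $B$ cover all but $c/(2C)$ of the measure $\mu$. Choose the one among them with the largest current mass. The two properties of $B$ and the stationarity of the chain give the assertion after the stage.

Let $y$ be the final point. When all stages succeed, $y-z$ is a fixed number plus an integer polynomial in $\theta$ of degree at most $r$, with coefficients $O(N)$. Along chain $j$, the coefficient of $\theta^j$ in the displacement never decreases, so each of its values is reached by at most one rising step. Given the earlier stages, stage $j$ therefore succeeds with a prescribed coefficient with probability at most $1/N$. The later chains do not change this coefficient. Hence, for every $y_0$,
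$$
\PP(\text{success},\ y=y_0\mid z)\le N^{-(r-j_0+1)}.
$$

Now condition on success. Jensen's inequality gives $H(y\mid z)\ge(r-j_0+1)\log N-\log(1/c)$. Proposition~\ref{prop:rank} gives $H(y\mid z)\le(s+\eps)(r+1)\log N+O(1)$ for every $\eps>0$. Thus $r-j_0+1\le s(r+1)$ for every $r>j_0$, which is impossible because $s<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
Here $\theta=\beta$ and $m=1$. For transcendental $\beta$, use (b). For algebraic $\beta$, use (a): a conjugate with $|\theta'|<1$ satisfies
$$
|1+\theta'+\dots+\theta'^{n-1}|<n<1+\beta+\dots+\beta^{n-1}=a.\qedhere
$$
\end{proof}

\section{The remaining pairs and further questions}\label{sec:scope}

\subsection{The excluded pairs}

The nonresonant affine family of \cite[Theorem~1.1]{Zhao} contains no excluded pair. Its independent pairs fall under Theorem~\ref{thm:main}. For a dependent pair, the affine relation makes $\theta$ algebraic. All conjugates of $(\beta,\gamma)$ then lie on a rational line that misses $(1,1)$. This line meets the line through $(1,1)$ and $(\beta,\gamma)$ only at $(\beta,\gamma)$, so Theorem~\ref{thm:dep}(a) applies.

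Among pairs with an irrational base, rigidity remains undecided only for two kinds of pairs \eqref{eq:dep}. In the first, $\theta\in\mathcal N$ is transcendental and $n<2m$. In the second, $\theta$ is algebraic, its other conjugates lie in the open unit disc, and those of largest modulus satisfy $\theta'^n-1=a(\theta'^m-1)$. An example is $(\varphi^2,\varphi^3)$ for the golden ratio $\varphi$, where $a=2$. For both kinds, a counterexample would need positive entropy.

For rational bases, two examples show that Theorem~\ref{thm:main}(ii) has the right form. First, the finite set can be larger than $F$. The points $8/45$ and $28/45$ are exchanged by $T_{7/2}$ and fixed by $T_{46}$. Second, independence cannot be dropped. On the Cantor set of points whose digits in base $7/2$ lie in $\{0,2\}$, the maps $T_{7/2}^2$ and $T_{49/4}$ agree. So every Bernoulli measure on that set belongs to $\common(7/2,49/4)$.

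\subsection{Further questions}

Is every pair of distinct bases with an irrational base rigid? The pair $(\varphi^2,\varphi^3)$ is a natural test. It has no other expanding absolute value, and the mean drift in \eqref{eq:drift} vanishes, so neither of our mechanisms applies in positive entropy.

Can the finite set in Theorem~\ref{thm:main}(ii) be described explicitly in terms of the two rational bases? Our use of Berend's theorem gives no bound on its size.

\section*{Use of generative AI}
This paper, including its proofs, was produced by an AI system and has not been independently refereed.

\end{document}
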